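\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{exem}[teo]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}

\begin{document}

\begin{center}
{\LARGE Periodicity of DLR Measures for Symmetric\\[1mm] Nearest-Neighbor Models on the Square Lattice}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip.8cm

\begin{quote}
{\small\textbf{Abstract.} We prove that every DLR measure of a nearest-neighbor model on $\Z^2$ with a bounded symmetric interaction is invariant under the even translations. When the Boltzmann weight is a positive semidefinite kernel, it is invariant under all translations. The spin space, the single-site measure and the positive temperature are arbitrary, and no correlation inequality, spin symmetry or information on the phase diagram is needed. This extends the translation invariance in the Aizenman--Higuchi theorem to all such models, and proves for them Dobrushin's conjecture that planar interfaces are never localized.}
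\end{quote}

\section{Introduction}

A \emph{DLR measure} is a probability measure whose conditional distributions in finite volumes are prescribed by an interaction \cite{Do1,LR,Geo}. The prescription is shift invariant, but the measure need not be. Dobrushin \cite{Do2} showed that the Ising model on $\Z^3$ has DLR measures with a rigid interface. He conjectured that interfaces are never localized in dimension two; see the account in \cite{GM}.

For the planar Ising ferromagnet, Aizenman \cite{Ai} and Higuchi \cite{Hi} proved that all DLR measures are translation invariant. Georgii and Higuchi \cite{GH} gave a proof which covers some other positively associated models. The Potts ferromagnet was treated by Coquille, Duminil-Copin, Ioffe and Velenik \cite{CDIV} below the critical temperature, and by Glazman and Manolescu \cite{GM} at a first-order transition. These proofs depend on correlation inequalities and on percolation representations. For general discrete models, the results of Dobrushin and Shlosman \cite{DS} and of Lebowitz and Mazel \cite{LM} require low temperature. For the $XY$ model, Bricmont, Fontaine and Landau \cite{BFL} proved uniqueness among translation-invariant measures. Beltr\'an, Bissacot and Endo \cite{BBE}, in their study of DLR measures on Markov shifts, recall the old problem of removing this restriction.

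We show that the phenomenon has nothing to do with ferromagnetism. For \emph{every} bounded symmetric nearest-neighbor interaction on $\Z^2$, all DLR measures are invariant under the even sublattice (Theorem \ref{main}). This includes critical points, first-order transitions and massless phases.

The proof inserts and deletes layers of the lattice. Inserting a layer at a typical place has a bounded cost, because a symmetric transfer operator can be run forward and backward. The main work is to delete one. We show that deleting a layer around a hexagon of size $R$ costs at most a fixed power of $\log R$. On the other hand, if a DLR measure could distinguish the origin from a translate of it, each of $k$ nested hexagons would contribute a factor $(\log R)^{1/4}$ to this cost.

The entropy accounting for a forward and backward step comes from Sa\u glam's work \cite{Sag} on walks of symmetric matrices, and the use of lattice mirrors goes back to reflection positivity \cite{FILS}. The proof also borrows the increment argument of regularity lemmas, the optimality condition for the capacity of a channel, and Maxwell's description of planar self-stresses by piecewise affine functions.

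The paper is organized as follows. Section 2 states the theorem and sets up the cost of a step. In Section 3 we show that a long Markov bridge can skip a step on each of boundedly many intervals which together cover a row. In Section 4 we align these skips. Section 5 contains the proof of the theorem and its consequences.

\section{Preliminaries and previous results}

Let $S$ be a standard Borel space with an a priori probability measure, in which any single-site potential is absorbed. Let $w:S\times S\to(0,\infty)$ be measurable, \emph{symmetric}, and bounded away from zero and infinity. For finite $\Lambda\subset\Z^2$ and an event $E$, put
$$
Z_\Lambda(\sigma;E)=\int \one_E\prod_{\{x,y\}\cap\Lambda\ne\emptyset}w(\sigma_x,\sigma_y)\,d\sigma_\Lambda,\qquad Z_\Lambda(\sigma)=Z_\Lambda(\sigma;S^{\Z^2}),
$$
where the product is over nearest-neighbor edges.

\begin{defi}
A probability measure $\mu$ on $S^{\Z^2}$ is \emph{DLR} if $\mu(E\mid\sigma_{\Lambda^c})=Z_\Lambda(\sigma;E)/Z_\Lambda(\sigma)$ almost surely, for all $\Lambda$ and $E$.
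\end{defi}

Set $\LL=\Z^2$ if $w$ is a positive semidefinite kernel, and $\LL=\{x\in\Z^2:x_1+x_2\text{ is even}\}$ otherwise.

\begin{teo}\label{main}
Every DLR measure is invariant under the translations in $\LL$.
\end{teo}

\begin{exem}
The kernel $e^{\beta\langle a,b\rangle}$, with $\beta\ge0$, is positive semidefinite on any bounded subset of a Euclidean space. So all DLR measures are translation invariant for the clock and $O(N)$ models, and for the nematic models with weight $e^{\beta\langle a,b\rangle^2}$, in any bounded field. For the antiferromagnetic Potts model, and for the Ashkin--Teller model with couplings of any signs, they are invariant under the even translations.
\end{exem}

We use the following known results. A shift-invariant DLR measure exists, every DLR measure is a mixture of extremal ones, and distinct extremal ones are mutually singular \cite[Chapters 4, 5 and 7]{Geo}. If a symmetric kernel $K$ is bounded away from zero and infinity and $\rho$ is a probability density, then there is $\varphi\ge0$ with $\varphi\cdot K\varphi=\rho$ \cite{Si,RT}.

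Densities, entropies $H$ and scalar products refer to products of the a priori measure. Thus entropies are nonpositive. Mutual information is denoted by $I$, and $|m|$ is the mass of a measure $m$. Asymptotic statements concern sequences, and we pass to subsequences freely. We write $a\ll b$ for $a=o(b)$, $a\asymp b$ for a ratio bounded above and below, and \emph{w.h.p.} for probability $1-o(1)$. A \emph{positive fraction} is one bounded away from zero.

\begin{lema}\label{apriori}
After multiplying $w$ by a constant, $|\log Z_\Lambda(\sigma)|\le C|\partial\Lambda|$ for all $\Lambda$ and $\sigma$.
\end{lema}

\begin{proof}
Take a shift-invariant DLR measure, and let $s$ be the entropy of a spin given its lexicographic past. Normalize $w$ so that $s$ and the mean log-weight per site add up to zero. The chain rule gives $H(\sigma_\Lambda\mid\sigma_{\Lambda^c})\le s|\Lambda|\le H(\sigma_\Lambda)$. The first inequality and the DLR equations give $\E\log Z_\Lambda\le C|\partial\Lambda|$. The second and Jensen's inequality give $\E\log Z_\Lambda\ge-C|\partial\Lambda|$. Finally, $\log Z_\Lambda(\sigma)$ varies by at most $C|\partial\Lambda|$ with $\sigma$.
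\end{proof}

We keep this normalization. Changing $O(h)$ edges or boundary spins, or cutting out a region of perimeter $O(h)$, then changes a partition function by a factor $e^{O(h)}$. We use this without further comment.

The axes and the diagonals are the four \emph{mirror directions}. Let $A$ be a segment of a lattice line in one of them, and let $p$ be a shortest vector of $\LL$ normal to $A$. The strip between $A$ and $A+p$ is a \emph{layer}. Let $M_A$ be its transfer kernel, in which intermediate spins are integrated and edges inside $A$ or $A+p$ have weight $\sqrt w$. This kernel is symmetric and positive semidefinite. For $|p|=1$ this is the assumption on $w$, and otherwise $M_A=BB^*$ by reflection in the middle line. For adjacent segments $M_{A\cup A'}\asymp M_A\otimes M_{A'}$, and for a single site $M_A\asymp1$. Moreover $\|M_A\|\le C$, because $\|M_A\|^k\le\operatorname{Tr}M_A^k\le e^{C(k+|A|)}$ for all $k\geq2$.

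A \emph{row} is a disjoint union of at most six such segments, its \emph{sides}. Its sites, the \emph{columns}, are numbered $1,\dots,L$, side after side. A \emph{step} consists of $q_i\ge1$ layers on side $i$, with $q_i$ bounded, and has kernel $T=\bigotimes_iM_i^{q_i}$. All sets $A$ of columns below are unions of boundedly many intervals. We write $T_A$ for the step performed on $A$ only, the other columns being frozen. To \emph{thin} or \emph{thicken} a step on $A$ is to replace $q_i$ by $q_i-1$ or $q_i+1$ there.

\begin{defi}
Let $(X,X')$ have density $\pi$ and marginals $\rho,\rho'$. Its \emph{cost} for a kernel $K$ is
$$
\D=\E\,d,\qquad d=\log\frac{\pi(X,X')}{K(X,X')\sqrt{\rho(X)\rho'(X')}}.
$$
Equivalently, $\D=-\frac12H(X'\mid X)-\frac12H(X\mid X')-\E\log K$. If some columns are frozen, $X$ and $X'$ agree on them and the densities are conditional on them.
\end{defi}

\begin{lema}\label{cost}
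Let $\|K\|\le e^a$, with $a\ge1$.
\begin{itemize}
\item[i)] We have $\D\ge-a$ and $\E|d|\le\D+4a$.
\item[ii)] Conditioning on a variable $\kappa$ raises the mean cost by $\frac12I(\kappa;X'\mid X)+\frac12I(\kappa;X\mid X')$. In particular the cost is convex, and a law $\pi'\le\pi/c$ has cost at most $(\D+2a)/c$.
\item[iii)] The Markov composition of two couplings has, for the product of their kernels, at most the sum of their costs.
\item[iv)] Let $K=M_A^q$ and $0\le j\le2q$. There is a coupling of $\rho$ with itself, called a \emph{lazy step}, of cost at most $2\D+Cq$ for $M_A^j$.
\end{itemize}
\end{lema}

\begin{proof}
Item i) follows from $\E e^{-d}\le\langle\sqrt\rho,K\sqrt{\rho'}\rangle\le\|K\|$. Item ii) follows from the entropy formula; for the last claim, write $\pi=c\pi'+(1-c)\pi''$ and use i). Item iii) is the log-sum inequality.

For iv), we may condition on the frozen columns and assume $j\ge1$. Take $\varphi$ with $\varphi\cdot M_A^j\varphi=\rho$. The coupling $\varphi(x)M_A^j(x,x')\varphi(x')$ has cost $\D'=2\E\log(\varphi/\sqrt\rho)$. By Jensen and Cauchy--Schwarz,
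$$
e^{\D'-2\D}\le\langle\varphi,M_A^q\sqrt{\rho'}\rangle^2\le\langle\varphi,M_A^j\varphi\rangle\,\|M_A\|^{2q-j}\le e^{Cq}.\qedhere
$$
\end{proof}

Let $f,g\ge0$, and let $\D$ be the cost of the law proportional to $f(x)M_A^h(x,x')g(x')$. Composing this law with a lazy step and applying Jensen's inequality gives
\begin{equation}\label{insert}
\langle f,M_A^{h+1}g\rangle\ge e^{-2\D-Ch}\langle f,M_A^hg\rangle .
\end{equation}

Given a pair of rows $(X,X')$, the \emph{hybrid} $Y^A$ equals $X'$ on $A$ and $X$ elsewhere. For a \emph{position} $a\in\{0,\dots,L\}$, we write $Y^a=Y^{(0,a]}$ and denote its density by $\rho^a$.

\begin{lema}\label{hybrid}
Let $\pi$ have cost $\D$ for $T$.
\begin{itemize}
\item[i)] For $A\subset A'$, the pair $(Y^A,Y^{A'})$ has cost at most $\D+C$ for $T_{A'\setminus A}$.
\item[ii)] If $a$ is a random position independent of $(X,X')$, then $I(a;Y^a)\le C_0(\D+C_0)$, where $C_0$ is a constant.
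\item[iii)] Let $a\le a'$, $\int\rho^a\wedge\rho^{a'}\ge c$ and $\D\le1/c$. There are laws $\pi^\pm\le\pi/c$ with the following property. For each interval $A\subset(a,a']$, the first marginal of $\pi^-$ can be coupled with the second marginal of $\pi^+$ at cost $O_c(1)$ for the step thinned on $A$.
\end{itemize}
\end{lema}

\begin{proof}
i) By the chain rule, the costs of the three moves $X\to Y^A\to Y^{A'}\to X'$ add up to at most $\D+C$. Each of them is at least $-C$.

ii) By i) and Lemma \ref{cost} iv), there are lazy steps at $\rho^a$ on the sides of $(0,a]$. Compose them with the move $Y^a\to X'$. For each $a$ this gives a pair $(Z,X')$, with $Z\sim\rho^a$, of cost at most $C(\D+C)$ for $T$. The mixture over $a$ has cost at least $-C$, so Lemma \ref{cost} ii) bounds $I(a;Z\mid X')$. As $X'$ is independent of $a$, this is at least $I(a;Z)$.

iii) Let $\chi$ be the normalization of $\rho^a\wedge\rho^{a'}$. Obtain $\pi^-$ by reweighting $\pi$ with a function of $Y^a$ so that $Y^a\sim\chi$, and obtain $\pi^+$ likewise with $Y^{a'}$. Both have bounded cost. Compose the move $X\to Y^a$ under $\pi^-$, then lazy steps at $\chi$ on $(a,a']$, then the move $Y^{a'}\to X'$ under $\pi^+$. The lazy steps have $q_i-1$ layers on $A$ and $q_i$ layers elsewhere.
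\end{proof}

\section{Skipping steps of a bridge}

Consider $n$ consecutive steps, with rows $X_0,\dots,X_n$. They fill at most six rectangles. We give their lateral sides fixed or free boundary conditions, so that step $t$ has a kernel $T_t\asymp T$.

\begin{defi}
A \emph{bridge} is the Gibbs distribution $\mu$ on these rectangles with additional bounded nonnegative weights $f(X_0)$ and $g(X_n)$. Its partition function is denoted by $Z$. It is \emph{efficient} if the costs of the pairs $(X_t,X_{t+1})$ for $T$ add up to $O(n)$.
\end{defi}

The rows of a bridge form a Markov chain. The density of $X_t$ is $\rho_t=f_tg_t$, and that of $(X_t,X_{t+1})$ is $f_tT_tg_{t+1}$, where $f_t,g_t$ are the forward and backward partition functions, suitably normalized. With $\psi_t=\frac12\log(f_t/g_t)$, the latter density is
\begin{equation}\label{psi}
T_t(x,x')\sqrt{\rho_t(x)\rho_{t+1}(x')}\;e^{\psi_t(x)-\psi_{t+1}(x')}.
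\end{equation}
By telescoping, $\mu$ is efficient if and only if $(X_0,X_n)$ has cost $O(n)$ for $T^n$.

\begin{prop}\label{cover}
Let $\mu$ be efficient, and assume that
$$
n\gg\log 2L,\qquad\log n\ll\Gamma\le\sqrt n,\qquad 1\ll Q\le\min\{n^{1/4},n/\log2L\}.
$$
Along a subsequence, there are constants $N$ and $\theta>0$ such that the following objects exist for every fixed $W$:
\begin{itemize}
\item an interval $J\subset[0,n]$ with $|J|\ge n/Q$;
\item measures $m_\kappa\le\mu$ with $|m_\kappa|\ge e^{-o(|J|)}$ and $\sum_\kappa|m_\kappa|\ge e^{-o(\Gamma)}$;
\item events $\Omega_\kappa$ depending only on the rows not interior to $J$, no configuration lying in more than $e^{o(\Gamma)}$ of them;
\item for each $\kappa$, disjoint and possibly empty intervals $A_1,\dots,A_N$, each inside one side, which cover all but $N$ columns;
\item for each $\kappa$, a set $\mathcal Y_\kappa\subset J^{NW}$ of positive density, whose elements $(y_{k,j})$ consist of distinct times at distance at least $\theta|J|$ from the ends of $J$, and a set $\mathcal S_\kappa\subset J$ of density $1-o(1)$.
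\end{itemize}
They have the following property. Choose $\kappa$ and $(y_{k,j})\in\mathcal Y_\kappa$. Thin each step $y_{k,j}$ on any subinterval of $A_k$, and thicken boundedly many other steps in $\mathcal S_\kappa$ on any intervals. Let $\G$ be an intersection of boundedly many events, each of which holds w.h.p. for $\nu_\kappa=m_\kappa/|m_\kappa|$ and depends only on the spins between two consecutive modified steps. Then the modified partition function restricted to $\Omega_\kappa\cap\G$ is at least $e^{-o(\Gamma)}|m_\kappa|Z$.
\end{prop}

\begin{proof}
\emph{Step 1: an optimal decomposition.} A \emph{scheme} consists of:
\begin{itemize}
\item[a)] an interval $J$ with $n/|J|\ll Q$, so that $|J|\gg\Gamma+\log2L$;
\item[b)] $e^{o(|J|)}$ measures $m_\kappa$ with $\sum m_\kappa\le\mu$ and $\sum|m_\kappa|\ge e^{-o(\Gamma)}$;
\item[c)] events $\Omega_\kappa$ carrying $m_\kappa$, no configuration lying in more than $e^{o(\Gamma)}$ of them; each is the intersection of an event of the rows up to the start of $J$ and an event of the rows from its end on;
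\item[d)] nondecreasing maps $a_\kappa:[0,1]\to\{0,\dots,L\}$, and discrete variables $\zeta_t=\zeta_t(\kappa,X_t,X_{t+1})$.
\end{itemize}
All $m_\kappa$ are obtained by reweighting $\mu$ with functions of the rows. Sample $\kappa$ and the rows from the normalized family $(m_\kappa)$. Independently, sample a step $t$ of $J$ and $U\in[0,1]$ uniformly. Let $\omega=(\kappa,t,\zeta_t)$, and let $Y$ be the hybrid of $(X_t,X_{t+1})$ at position $a_\kappa(U)$. Put $\mathbf I=I(U;Y\mid\omega)$, and let $\mathbf D$ be the mean cost of $(X_t,X_{t+1})$ given $\omega$. The \emph{value} of the scheme is
$$
\Theta=\mathbf I-2C_0\mathbf D .
$$
By Lemma \ref{hybrid} ii) values are bounded above, and by efficiency the trivial scheme has value bounded below. Let $\Theta^*$ be the supremum of $\limsup\Theta$ over all schemes along all subsequences. A diagonal argument gives a scheme with $\Theta\to\Theta^*$. We call such schemes \emph{optimal}. They all satisfy $\mathbf I,\mathbf D\le C_1+o(1)$, with one constant $C_1$.

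A \emph{refinement} is a scheme obtained by the following operations.
\begin{itemize}
\item Split each $m_\kappa$ into $e^{o(|J|)}$ pieces, and keep a positive fraction of the total mass.
\item Replace $J$ by a subinterval of comparable length.
\item Add to $\zeta_t$ a variable whose mean entropies given $(\kappa,X_t)$ and given $(\kappa,X_{t+1})$ are $o(1)$.
\end{itemize}
We claim that a refinement of an optimal scheme is optimal, and that the conditional law of $U$ given $(Y,\omega)$ changes by $o(1)$ in mean total variation.

Indeed, conditioning on additional data $\omega'$ raises $\mathbf I$ by $I(U;\omega'\mid Y,\omega)$. It raises $\mathbf D$ by $o(1)$, by Lemma \ref{cost} ii). For the third operation this is the assumption. For a splitting, $\mu$ is Markov, so each of the two mutual informations, summed over $t$, is at most the mean relative entropy of a normalized piece with respect to $\mu$. This is at most the mean of $\log(1/|m_\kappa|)$ over the pieces, which is $o(|J|)$.

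First let $\omega'$ record only whether the piece is kept, and whether $t$ is before, in or after the subinterval. The resulting parts have mean value at least $\Theta^*-o(1)$. Each part of nonvanishing weight is a scheme, so its value is at most $\Theta^*+o(1)$. Hence these parts are optimal and $I(U;\omega'\mid Y,\omega)\to0$. The same comparison applies to the remaining conditioning inside the kept part. Pinsker's inequality proves the claim.

\smallskip
\emph{Step 2: colors.} Fix an optimal scheme. For $b\in[0,1]$, a position $0<i<L$ has color \emph{left} at time $t$ if, in this scheme, the conditional probability of $U\le b$ given $\omega$ and $Y=Y^i_t$ is at least $1/2$. Otherwise its color is \emph{right}. Colors are functions of $(\kappa,X_t,X_{t+1})$ and stay fixed from now on. We prove that there is $\varepsilon>0$, depending only on $C_1$, with the following property.

\smallskip
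$(*)$ \emph{In any refinement, let $i=i(\kappa)$ be a position which is left with probability at least $1/6$. Then there is $c>0$ such that, for a positive fraction of $\omega$, the conditional cost is at most $1/c$ and $\int\rho^{a_\kappa(u)}_\omega\wedge\rho^i_\omega\ge c$ for some $u<b-\varepsilon$. The same holds for right positions, with $u>b+\varepsilon$.}

\smallskip
Let $\bar\rho_\omega$ be the conditional density of $Y$. Change the law of the position by giving probability $s$ to $i(\kappa)$. This yields a scheme with the same $\mathbf D$, and with information at least $(1-s)\mathbf I+sR_s$. Here $R_s$ is the mean relative entropy of $\rho^i_\omega$ with respect to $(1-s)\bar\rho_\omega+s\rho^i_\omega$. By optimality, $R_s\le C_1+o(1)$ for each fixed $s$. The entropy inequality now gives $s_0>0$, depending only on $C_1$, such that an event of probability at most $s_0$ for $(\omega,Y)$ has probability at most $1/12$ for $(\omega,Y^i_t)$.

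Consider four events for $(\omega,y)$, with conditional probabilities taken given $\omega$ and $Y=y$:
\begin{itemize}
\item $|U-b|\le\varepsilon$ has conditional probability at least $1/8$;
\item the conditional probability of $U\le b$ differs by at least $1/8$ from that in the original scheme;
\item $\rho^{a_\kappa(U)}_\omega(y)>C_2\bar\rho_\omega(y)$ has conditional probability at least $1/8$;
\item $\rho^i_\omega(y)>C_2\bar\rho_\omega(y)$.
\end{itemize}
For $(\omega,Y)$ their probabilities are at most $16\varepsilon$, $o(1)$, $8(C_1+2)/\log C_2$ and $1/C_2$. Choose $\varepsilon$, with $1/\varepsilon$ an integer, and $C_2$ so that the sum is less than $s_0$. With probability at least $1/12$, the hybrid $y=Y^i_t$ is then left and avoids all four events. For such $y$,
$$
\int_0^{b-\varepsilon}\big(\rho_\omega^{a_\kappa(u)}\wedge\rho_\omega^i\big)(y)\,du\ge\frac{\rho^i_\omega(y)}{8C_2},
$$
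because $\rho^{a}\wedge\rho^i\ge\rho^a\rho^i/(C_2\bar\rho)$ when both densities are at most $C_2\bar\rho$. Integrating, and using $\mathbf D\le C_1+o(1)$, proves $(*)$.

\smallskip
\emph{Step 3: finding the cuts.} Let $\mathcal B=\{0,\varepsilon,2\varepsilon,\dots,1\}$ and $N_0=|\mathcal B|+1$. Divide $J$ into $2N_0+1$ equal blocks. For each $b\in\mathcal B$ and each block, perform a bisection search in $\{0,\dots,L\}$. Declare $0$ left and $L$ right. Query the midpoint, answer with its majority color in the block, and replace the endpoint of that color. Stop at two adjacent positions. Let $\lambda_k$ be the number of initial answers common to blocks $k$ and $k+1$, with $\lambda_k=\infty$ if the two searches coincide.

For $1\le k\le N_0$, the $k$-th \emph{zone} consists of blocks $k+1,\dots,k+N_0$. Call it bad for $b$ if $\lambda_k$ and $\lambda_{k+N_0}$ are both smaller than
$$
\lambda=\min\{\lambda_{k+1},\dots,\lambda_{k+N_0-1}\}.
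$$
Two zones $k<k'$ cannot both be bad, since this would give $\lambda_{k+N_0}<\lambda_{k'}<\lambda_{k+N_0}$. So some zone is bad for no $b$.

Fix this zone and $b$. If $\lambda<\infty$, let $i_b^-=i_b^+$ be the position queried after the $\lambda$ common answers. Otherwise let $i_b^-,i_b^+$ be the final pair. In both cases $i_b^+-i_b^-\in\{0,1\}$. Unless it is $0$, the position $i_b^-$ has majority color left in some block of the zone. Unless it is $L$, the position $i_b^+$ has majority color right in some block of the zone. Moreover, the pair is determined by $\lambda$ and by the search in one of the two blocks adjacent to the zone, which lie \emph{outside} it.

Extend $a_\kappa$ by $0$ on $(-\infty,0]$ and by $L$ on $[1,\infty)$, redefining it at $0$ and $1$. The intervals
$$
(a_\kappa(b-\varepsilon),i_b^-],\qquad(i_b^+,a_\kappa(b+\varepsilon)],\qquad b\in\mathcal B,
$$
cover all but $|\mathcal B|$ columns. Shrink them to disjoint intervals with the same union, and split these among the sides. This gives $A_1,\dots,A_N$, with $N=12|\mathcal B|$. Each nonempty $A_k$ comes with a position, a color, and a block in which the position has that color at least half of the time.

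Remove the first and last eighth of each block, and cut the rest into $10NW$ equal sub-blocks. A majority color has frequency at least $1/6$ in at least a fifth of them. So we can assign to each pair $(k,j)$, with $j\le W$, its own sub-block, in which the position of $A_k$ has its color with frequency at least $1/6$.

Split the $m_\kappa$ according to all these data. Keep the most likely choice of the zone, the sub-blocks, the colors and the set of empty $A_k$, and rename the zone $J$. Add to $\Omega_\kappa$ the condition that the searches in the adjacent blocks give the recorded positions. The number of pieces grows by a factor $L^{O(1)}$, but the multiplicity in c) grows only by $(\log4L)^{O(1)}=e^{o(\Gamma)}$. Thus we have a refinement. We take $\theta=1/(9N_0)$.

\smallskip
\emph{Step 4: the skips.} By b) and c), we may discard a fraction $o(1)$ of the mass so that $|m_\kappa|\ge e^{-o(|J|)}$ and
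$$
\nu_\kappa\le e^h\mu_\kappa,\qquad\mu_\kappa:=\mu(\,\cdot\mid\Omega_\kappa),
$$
for some $1\ll h\ll\Gamma$. On $J$, the measure $\mu_\kappa$ is a bridge. Let $f_t,g_t,\psi_t$ refer to it, and put $\Delta_t=|\psi_t(X_t)-\psi_{t+1}(X_{t+1})|$.

By \eqref{psi}, $\psi_t-\psi_{t+1}$ equals, up to $O(1)$, the variable $d$ of $\nu_\kappa$ minus half the logarithms of the forward and backward transition ratios $\nu_\kappa/\mu_\kappa$. The means of each of these logarithms add up over $t$ to at most $h$. Hence, by Lemma \ref{cost} i), the mean of $\Delta_t$ over $\kappa$, $t$ and $\nu_\kappa$ is bounded. Let $\mathcal S_\kappa$ be the set of $t$ at which both the cost and $\E\Delta_t$ under $\nu_\kappa$ are at most $h$. It has density $1-o(1)$ for all $\kappa$ but a fraction $o(1)$, which we discard.

Define the \emph{level} $\ell_t=\lfloor\psi_t(X_t)/h+\vartheta\rfloor$. For a suitable $\vartheta\in[0,1)$, the mean of $|\ell_t-\ell_{t+1}|$ is $O(1/h)$. So $\ell_t$ may be added to $\zeta_t$.

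List the assigned sub-blocks $B_1,B_2,\dots$ from the latest to the earliest. We ignore those of empty intervals, where any time will do. Suppose that for a positive fraction of the tuples $(\kappa,t_1,\dots,t_r)$, with $t_l\in B_l$, we have a law $\nu^r$ obtained by reweighting $\nu_\kappa$ with a bounded function of $X_{t_r}$. We start from $\nu^0=\nu_\kappa$. For small $c$, the measures $c|m_\kappa|\nu^r/(|B_1|\cdots|B_r|)$ form a refinement on $B_{r+1}$, because $n^r=e^{o(\Gamma)}$.

Let $A_k$ be the interval assigned to $B_{r+1}$. Apply $(*)$ to its position, then apply Lemma \ref{hybrid} iii) given $\omega$, and average over $\zeta_t$. For a positive fraction of $(\kappa,t_1,\dots,t_r,t)$ we obtain probability densities $\alpha,\beta$ such that:
\begin{itemize}
\item $\alpha$ and $\beta$ are bounded by a constant times the marginals of $\nu^r$ at $t$ and $t+1$;
\item for each subinterval of $A_k$, they have a coupling of cost $O(1)$ for the thinned step, with $\E\Delta_t=O(h)$.
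\end{itemize}
The last bound holds because the two samples in Lemma \ref{hybrid} iii) have the same level $\ell_t$. Put $t_{r+1}=t$, and reweight $\nu_\kappa$ so that $X_t\sim\alpha$ to obtain $\nu^{r+1}$. At the end, a positive fraction of the $\kappa$ have a set $\mathcal Y_\kappa$ of successful tuples of positive density. We keep these $\kappa$.

\smallskip
\emph{Step 5: gluing.} Call the maximal runs of unmodified steps \emph{slabs}. We build a law $\tilde\nu$ backward in time, starting from $\nu_\kappa$. At stage $r$, reweight the current law so that $X_{t_r+1}\sim\beta$, and forget the earlier rows. Attach $X_{t_r}$ by the coupling, and attach the earlier rows by $\nu_\kappa(\,\cdot\mid X_{t_r})$. To thicken a step $s\in\mathcal S_\kappa$, replace the connection across it by a lazy step of one layer, taken conditionally on $\ell_s$, followed by the ordinary step. This keeps the laws on both sides, and has cost $O(h)$ by Lemmas \ref{cost} and \ref{hybrid} i).

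The law $\tilde\nu$ is Markov at the rows bounding the slabs. On each slab it is at most $C\nu_\kappa$. Each connecting pair has cost $O(h)$ and $\E\Delta_t=O(h)$. Thus $\Omega_\kappa\cap\G$ holds w.h.p., and the density of $\tilde\nu$ is
$$
\prod_{\text{slabs}}\tilde\nu(\text{slab})\prod_{\text{connections}}\frac{\tilde\nu(x,x')}{\tilde\nu(x)\tilde\nu(x')}.
$$
Each slab factor is at most $Ce^h\mu_\kappa(\text{slab})$, and $\mu_\kappa(\text{slab})$ is the weight of the slab times $f$ at its first row and $g$ at its last. W.h.p., each connecting row has density at least $e^{-h}fg$, and $\tilde\nu(x,x')\le e^{o(\Gamma)}\tilde T(x,x')\sqrt{\tilde\nu(x)\tilde\nu(x')}$, where $\tilde T$ is the modified kernel. So a connection, together with the adjacent factors $g_t(x)f_{t+1}(x')$, contributes at most
$$
e^{o(\Gamma)}\,\tilde T(x,x')\,e^{\psi_{t+1}(x')-\psi_t(x)}\le e^{o(\Gamma)}\,\tilde T(x,x').
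$$
Therefore, w.h.p., $\tilde\nu$ is at most $e^{o(\Gamma)}/(\mu(\Omega_\kappa)Z)$ times the modified weight. Integrating and using $\mu(\Omega_\kappa)\ge|m_\kappa|$ finishes the proof.
\end{proof}

\begin{coro}\label{crude}
For each $a$ there is $C$ with the following property. If $h\ge C\log2|A|$, if $f,g\ge0$ are bounded and have $L^2$ norm at most $1$, and if $\langle f,M_A^hg\rangle\ge e^{-ah}$, then $\langle f,M_A^{h\pm1}g\rangle\ge e^{-Ch}$.
\end{coro}

\begin{proof}
By Jensen's inequality, the end rows of the corresponding bridge have cost at most $ah$. The case $+$ is then \eqref{insert}. If the case $-$ failed, there would be a sequence of counterexamples with $C\to\infty$. Apply Proposition \ref{cover} with $W=1$ and $\Gamma=\sqrt h$, take one $\kappa$, and thin once on each $A_k$. Cutting along the ends of the $A_k$ shows that the modified product of kernels is at most $e^{O(h)}M_A^{h-1}$ pointwise. This is a contradiction.
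\end{proof}

\section{Removing a layer}

The skips of Proposition \ref{cover} occur at different times. We now align them by inserting and deleting layers along short segments.

The geometry is encoded as follows. Let $\Phi$ be a continuous piecewise affine function, with gradient in $\LL$ and creases in mirror directions. Across a crease, $\nabla\Phi$ jumps by $jp$, where $p$ is the shortest normal vector in $\LL$ pointing in the direction of crossing. Translate each cell by $\nabla\Phi$. Adjacent cells move apart by $jp$ and do not slide. Hence, \emph{if $j$ layers are inserted along each crease} (or $-j$ deleted when $j<0$), \emph{the resulting graph is again a portion of the square lattice, except in bounded neighborhoods of the vertices.} In it, each cell is displaced by $\nabla\Phi$.

Let $V$ be a rectangle of diameter at most $d_0$, where $d_0\to\infty$. Fix a small angle and a mirror direction. Let $\gamma$ be a random segment of a lattice line in this direction. Assume that the rhombus with long diagonal $\gamma$ and the given angle stays in $V$, or leaves it only through a side perpendicular to $\gamma$. Let $\Diamond$ be its intersection with $V$. We call $\gamma$ \emph{generic} if the law of its line and two endpoints is at most a constant times the uniform law on the segments within distance $O(d_0)$ of $V$. Let $Z^j_\Diamond(\sigma)$ be the partition function of $\Diamond$ with $j$ layers inserted along $\gamma$, each half keeping its boundary spins.

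\begin{lema}\label{short}
Let $\gamma$ be generic. Let $\nu$ be a probability measure whose conditional law in $V$ has mean relative entropy $O(d_0)$ with respect to the DLR conditional law.
\begin{itemize}
\item[i)] If $\nu$ is DLR and $\Gamma\to\infty$, then $Z^1_\Diamond\ge e^{-\Gamma}Z_\Diamond$ w.h.p.
\item[ii)] If $\log d_0\ll\Gamma\le d_0$ and $j\in\Z$ is fixed, there are events $\G_\gamma$, depending on the spins in $\Diamond$ and on its boundary, such that $\E\,\nu(\G_\gamma)\to1$ and $Z^j_\Diamond(\sigma)\ge e^{-o(\Gamma)}Z_\Diamond(\sigma;\G_\gamma)$ for all $\sigma$.
\end{itemize}
\end{lema}

\begin{proof}
Let $1\le h\ll d_0$. Consider the band of $h$ layers starting at $\gamma$, shortened by $O(h)$ at its ends so that it lies well inside $\Diamond$. Let $X_0,X_h$ be its two long sides and $M$ its layer kernel. We first show that the cost of $(X_0,X_h)$ for $M^h$, given the boundary spins of $\Diamond$, has mean $O(h)$.

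For convex $\Delta\subset V$, let $\mathcal F(\Delta)$ be $H(\sigma_\Delta\mid\sigma_{\Delta^c})$ plus the mean log-weight of the edges meeting $\Delta$. This is $\E\log Z_\Delta$ minus a conditional relative entropy, so $\mathcal F(\Delta)=O(d_0)$. Let $\Delta^+_k$ be the part of the upper half of $\Diamond$ strictly above layer line $k$. Let $\Delta^-_k$ be the part strictly below line $k$ of the lower cone of $\Diamond$, moved up by $2h$ layers and intersected with $V$. For $0\le k\le h$, both lie in $\Diamond$.

Apply the chain rule to $\Delta_0^+\setminus\Delta_h^+$ and to $\Delta_h^-\setminus\Delta_0^-$. Drop all conditioning except on the boundary of $\Diamond$ and on the first side of the band. Bound the contribution of the end pieces by Lemma \ref{apriori}, and that of the interior of the band by $\E\log M^h$, with the edges inside $X_0$ and $X_h$ shared equally. This bounds the conditional cost by
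$$
\tfrac12\big[\mathcal F(\Delta^+_h)-\mathcal F(\Delta^+_0)\big]+\tfrac12\big[\mathcal F(\Delta^-_0)-\mathcal F(\Delta^-_h)\big]+Ch .
$$
A uniform segment is parametrized by its line and by the apex of either cone. For a fixed apex, the sum of the corresponding bracket over the lines telescopes to $O(hd_0)$. So the cost has mean $O(h)$ for a uniform segment. As it is at least $-Ch$, the same holds for a generic one.

With $h=1$, item i) now follows from \eqref{insert} and Markov's inequality.

For ii), choose $\log d_0\ll h\ll\Gamma'\ll\Gamma$. Let $\G_\gamma$ be the event that the weight of $\sigma_\Diamond$ is at most $e^{\Gamma'}Z^j_\Diamond$ times its conditional $\nu$-density given the boundary spins. Integrating gives $Z_\Diamond(\sigma;\G_\gamma)\le e^{\Gamma'}Z^j_\Diamond(\sigma)$.

Suppose that $\G_\gamma$ does not hold w.h.p. Then there are $\gamma$ and boundary spins for which the cost is $O(h)$ and $\G_\gamma^c$ has conditional probability bounded below. Let $\pi$, with marginals $\rho,\rho'$, be the law of $(X_0,X_h)$ conditioned also on $\G_\gamma^c$. It has cost $O(h)$, and
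$$
\pi(x,x')\le e^{Ch-\Gamma'}f(x)M^h(x,x')g(x')/Z^j_\Diamond,
$$
where $f,g$ are the partition functions below and above the band. With probability at least $1/2$ we have $|d|=O(h)$, and hence $fg/\sqrt{\rho\rho'}\ge e^{\Gamma'-O(h)}Z^j_\Diamond$.

W.h.p. $\log(f/\sqrt\rho)$ is $O(d_0^2)$. Fixing its most likely integer part gives sets $B,B'$ with
$$
\inf_B\frac f{\sqrt\rho}\ \inf_{B'}\frac g{\sqrt{\rho'}}\ge e^{\Gamma'-O(h)}Z^j_\Diamond,\qquad
\langle\one_B\sqrt\rho,M^h\one_{B'}\sqrt{\rho'}\rangle\ge e^{-O(h)} .
$$
By Corollary \ref{crude}, used $|j|$ times, $\langle f,M^{h+j}g\rangle\ge e^{\Gamma'-O(h)}Z^j_\Diamond$. But the left side is at most $e^{O(h)}Z^j_\Diamond$, a contradiction.
\end{proof}

\begin{prop}\label{thin}
Let $\mu$ be an efficient bridge with $n\gg\log2L$ steps, whose sides have length much larger than $n$. Let $\log n\ll\Gamma\le\sqrt n$, let $m_i\in\{1,2\}$ with $m_i\le q_i$, and let $\mathcal T\subset[0,n]$ have density $1-o(1)$. Along a subsequence, there is a step $\tau\in\mathcal T$ such that deleting $m_i$ of its layers on the whole of each side $i$ leaves a partition function at least $e^{-o(\Gamma)}Z$.
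\end{prop}

\begin{proof}
Apply Proposition \ref{cover} with $W=2(W_0+1)$, where $W_0=\lceil10/\theta\rceil$. Let $Q$ grow so slowly that $\mathcal T$ has density $1-o(1)$ in $J$. Fix $\kappa$. Call $A_k$ \emph{long} if its length exceeds a large constant times $|J|$. The columns outside the long intervals form boundedly many gaps of length $O(|J|)$.

Choose the skip times uniformly in $\mathcal Y_\kappa$. Choose $\tau$ uniformly among the points of $\mathcal T$ in the middle half of $J$. For each long interval on side $i$, carry out the following construction $m_i$ times, using different skip times $y_0,\dots,y_{W_0}$ of that interval each time.

Put $\tau_0=\tau$ and $\tau_{W_0}=y_0$. For $0<j<W_0$, choose $\tau_j$ uniformly within distance $\theta|J|/10$ of the linear interpolation. For $1\le j\le W_0$, put
$$
s_j=y_j+\tau_j-\tau_{j-1}.
$$
All these times lie in $J$, at distance of order $|J|$ from its ends, and $s_j\in\mathcal S_\kappa$ w.h.p. Use Euclidean coordinates $(x,y)$ along and across the side, and identify times with heights. Let $\phi_j(y)$ be the compactly supported function with
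$$
\phi_j''=\delta_{\tau_{j-1}}-\delta_{\tau_j}-\delta_{y_j}+\delta_{s_j}.
$$
It exists by the choice of $s_j$. It has constant sign and slopes in $\{0,\pm1\}$. Define
$$
\Phi_j(x,y)=\operatorname{sgn}(\phi_j)\,\big(|\phi_j(y)|-\operatorname{dist}(x,[x_j,x_j'])\big)_+ .
$$
The parts of its support outside $[x_j,x_j']$ are its two \emph{caps}. We reserve for every cap its own range of columns, of length $O(|J|)$, inside the long interval and within distance $O(|J|)$ of its end. We choose $x_j$ and $x_j'$ independently and uniformly in subranges of length $|J|$.

On side $i$, with layer vector $p$, let
$$
\Phi_0=-m_i|p|(y-\tau)_+,\qquad\Phi=\Phi_0+|p|\sum\Phi_j,
$$
where the sum runs over all the functions just constructed on that side. Both have gradient in $\LL$, and they agree outside a compact subset of the interior of the rectangle. So inserting and deleting layers along the creases of $\Phi$ gives the same graph as doing so for $\Phi_0$, up to bounded changes. The latter is the graph in the statement.

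The creases of $\Phi$ at heights $y_j$ and $s_j$ ask for one layer to be deleted or inserted on a single subinterval of the long interval. Proposition \ref{cover} provides these modifications. The creases at heights $\tau_0,\dots,\tau_{W_0-1}$ cancel, except within distance $O(|J|)$ of the gaps and of the ends of the long intervals. All other creases lie in the caps. Subdivide the remaining creases at their crossings and at all modified steps. We obtain boundedly many \emph{pieces}.

These pieces are generic in rectangles of size $O(|J|)$ and height $J$. To see this, take $\tau$, the skip times, the intermediate $\tau_j$ and the cap positions as coordinates. Their joint law is bounded by a constant times the uniform law on a box. Any two distinct heights among the $\tau_j,y_j,s_j$ are independent linear forms in them. A piece not parallel to the rows has its ends at two such heights, and its lateral position involves the position of its cap. A piece parallel to the rows lies at one such height. Each of its ends is a cap position, or a cap position shifted by a difference of heights, or lies on a lateral side. In the last case we prolong it by an independent uniform length. Thus, on each of finitely many ranges of the parameters, the line and the two ends of a piece are three independent affine forms.

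With probability at least $1/2$, distinct heights, and pieces with no common endpoint, are at distance at least $c|J|$. If the angle is small enough, the rhombi of the pieces are then disjoint, and each lies between two consecutive modified steps, after removing $O(1)$ sites at its tips. The relative entropy of $\nu_\kappa$ with respect to $\mu$ is $o(|J|)$, so Lemma \ref{short} ii) applies to $\nu_\kappa$. Fix parameters for which the rhombi are placed as described, all $s_j$ lie in $\mathcal S_\kappa$, and all the events $\G_\gamma$ hold w.h.p.

Use Proposition \ref{cover} with $\G=\bigcap\G_\gamma$. Then condition on the spins outside the rhombi and use Lemma \ref{short} ii) in each of them. The rows outside $J$ are not affected. Hence the partition function with step $\tau=\tau(\kappa)$ thinned, restricted to $\Omega_\kappa$, is at least $e^{-o(\Gamma)}|m_\kappa|Z$. Keep the value of $\tau$ with the largest total mass, which loses a factor at most $n$, and sum over $\kappa$. The bound on the multiplicity of the $\Omega_\kappa$ concludes the proof.
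\end{proof}

\section{Periodicity of DLR measures}

Let $z$ be one of $(1,0),(0,1)$ if $\LL=\Z^2$, and one of $(1,\pm1)$ otherwise. These vectors generate $\LL$. Let $z^\perp$ be $z$ rotated by a right angle. In the basis $(z,z^\perp)$, define
$$
\mathcal P_+=\{(2,0),(1,1),(0,1),(-1,0),(0,-1),(1,-1)\},\qquad\mathcal P_-=\mathcal P_+-z,
$$
and put $N_\pm(x)=\max_{P\in\mathcal P_\pm}\langle P,x\rangle$. Each $P\in\mathcal P_\pm$ is one or two layer vectors in a mirror direction. The difference of two consecutive ones is a single layer vector. The functions $N_\pm$ are positive away from $0$, they have the \emph{same} six rays as creases, and
\begin{equation}\label{N}
\nabla N_+-\nabla N_-=z,\qquad\tfrac12N_-\le N_+\le2N_- .
\end{equation}

Fix a sign, and write $N$ and $\mathcal P$. Consider the hexagon $\Pi=\Pi(c,r)=\{x:N(x-c)\le r\}$ and its dilation $\hat\Pi=\Pi+\operatorname{conv}\mathcal P$. Each side of $\hat\Pi$ contains the corresponding side of $\Pi$, translated by its vector $P$. Let $\eta$ denote the boundary spins of $\Pi$, except for $O(1)$ of them at the corners, and let $\hat\eta$ denote the spins at the corresponding boundary sites of $\hat\Pi$. Any value $\eta$ can serve as a boundary condition for both hexagons, the remaining spins being set to a fixed value. Define the \emph{gain}
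$$
G(\eta)=Z_{\hat\Pi}(\eta)/Z_\Pi(\eta).
$$
A \emph{random hexagon at scale $R$} has $r$ uniform in $[R,2R]$ and $c$ uniform in $[-\varrho,\varrho]^2$, where $\sqrt R\le\varrho\le R/10$. We write $\Pi^*=\Pi(c,r+(\log R)^3)$.

\begin{prop}\label{dilation}
For each $\delta>0$ there is $C$ such that the following holds for every DLR measure $\mu$ and all large $R$. With probability at least $1-\delta$, a random hexagon at scale $R$ satisfies
\begin{equation}\label{dil}
\E_\mu\big[\one_O\,\one_B(\hat\eta)/G(\hat\eta)\big]\ge(\log R)^{-C}
\end{equation}
for all sets $B$, and all events $O$ of the boundary spins of $\Pi^*$, such that $\mu(\{\eta\in B\}\cap O)\ge\delta$.
\end{prop}

\begin{proof}
Otherwise there is a sequence $R\to\infty$ along which, for a fraction $\delta$ of the hexagons, some admissible $B,O$ make the left side at most $e^{-\Gamma}$. We may take $\log\log R\ll\Gamma\le(\log\log R)^2$.

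Let $n=\lfloor(\log R)^2\rfloor$. Write $P_i=m_ip_i$, and choose integers $q_i\ge2$ such that $q=\langle P_i,q_ip_i\rangle$ does not depend on $i$. Take as row $t$, for $0\le t\le n$, the boundary of $\Pi(c,r+q(n+t))$, trimmed so that the rows fill six rectangles. The trimming length at the corners is uniform in $[C_3n,2C_3n]$, with $C_3$ large. Define six \emph{corner regions} of size $O(n)$, lying outside $\Pi$ and outside the rectangles, and adjacent to the lateral sides of the latter. Let $\xi$ be their boundary spins. Given $\xi$ and the event $\{\eta\in B\}\cap O$, the spins in the rectangles form a bridge.

This bridge is efficient with probability close to one. Indeed, let $\rho_s$ be the density of the boundary spins of $\Pi(c,s)$, and let $\psi_s=\log Z_{\Pi(c,s)}-\frac12\log\rho_s$, with the edges inside the boundary shared equally between its two sides. Then $\psi_s=O(R)$. As in \eqref{psi}, the cost of two such boundaries, for the partition function of the annulus between them, is $\E(\psi_s-\psi_{s'})$. For $s'-s=qn$, its average over $r$ is $O(n)$. Trimming and conditioning on $\xi$ change all densities by a factor $e^{O(n)}$. Conditioning on an event of probability $\delta$ is handled by Lemma \ref{cost} ii). Markov's inequality gives the claim.

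For a step $\tau$, consider $\Phi=\min\{N(x-c),r+q(n+\tau)\}$ on the exterior of $\Pi$. Its creases are the six sides of row $\tau$, along which $m_i$ layers are deleted, and six segments of rays, along which one layer is inserted. It moves each side of $\Pi$ by its vector $P$ and does not move anything beyond row $\tau$. So these operations turn the exterior of $\Pi$ into the exterior of $\hat\Pi$.

The parts of the creases in the corner regions are eighteen segments with disjoint rhombi. They are generic when $c$, $r$, the trimming length and a uniform $\tau$ vary, given $c$ and $r$ up to $O(n)$. By Lemma \ref{short} ii), w.h.p. there is a set $\mathcal T$ of steps, of density $1-o(1)$ and depending on $\xi$, for which these operations multiply the partition functions of the corner regions by at least $e^{-o(\Gamma)}$.

We can therefore choose a bad hexagon and a trimming length such that both properties hold for a set of $\xi$ of conditional probability at least $1/2$. For each such $\xi$, Proposition \ref{thin} gives $\tau\in\mathcal T$ for which the deletions in the rectangles also cost $e^{-o(\Gamma)}$. This is uniform in $\xi$, since that proposition applies to every sequence. Keep the most likely $\tau$ and integrate over $\xi$.

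Let $W_\Pi(\eta)$ and $W_{\hat\Pi}(\eta)$ be the exterior weights restricted to $O$. They are normalized so that $Z_\Pi W_\Pi$ and $Z_{\hat\Pi}W_{\hat\Pi}$ are, up to bounded factors, the densities of $\eta$ and $\hat\eta$ on $O$. We have shown that
$$
\int_BZ_\Pi W_{\hat\Pi}\ge e^{-o(\Gamma)}\int_BZ_\Pi W_\Pi\ge e^{-o(\Gamma)}.
$$
The left side is comparable to that of \eqref{dil}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that an extremal DLR measure $\mu$ is not invariant under $z$. It is then singular with respect to its translate $\mu'$. Let $C$ be the constant of Proposition \ref{dilation} for $\delta=1/4$, for both signs. Fix an integer $k_0>4(C+3)$, and put $\varrho_j=100^{(k_0+2)j}$.

Let $E_j^0$ be the event that $d\mu/d(\mu+\mu')>1/2$ on the box of radius $\varrho_j$. By the DLR equations it depends only on the spins on the boundary of the box. By martingale convergence, it holds eventually $\mu$-a.s. and fails eventually $\mu'$-a.s. Removing from $E^0_j$ its translate by $-z$ gives events $E_j$ such that
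\begin{equation}\label{E}
E_j\text{ holds for all large $j$, $\mu$-a.s.},\qquad E_j\cap(E_j\pm z)=\emptyset .
\end{equation}
Let $O_j=\bigcap_{l>j}E_l$. Then $\mu(O_j)\to1$, and the events $O_j\setminus E_j$ are disjoint. So $\mu(O_j\setminus E_j)\le1/j$ for infinitely many $j$. Let $j\to\infty$ through these values, and put $E=E_j$.

For $1\le k\le k_0$, let $\Pi_k$ be a random hexagon at scale $R_k=100^k\varrho_j$. The signs alternate, the radii are independent, and the center $c\in[-\varrho_j,\varrho_j]^2$ is common. By \eqref{N} these hexagons are nested, and their boundaries lie between the spins which determine $E$ and those which determine $O_j$. Note that $\log R_k\asymp j$. Write $\eta_k$ for the boundary spins and $G_k=G(\eta_k)$. Below, probabilities refer to the hexagons and $\mu$ jointly.

\smallskip
\emph{Step 1: w.h.p. $G_k\ge j^{-1/10}$.} Insert one layer along each of the six rays from $c$ to the corners of $\Pi_k$. This turns $\Pi_k$ into $\hat\Pi_k$. The rays are generic, since $k_0$ is fixed. By Lemma \ref{short} i), each of them costs at most a factor $j^{-1/100}$ w.h.p. Integrate over the spins outside the rhombi, given $\eta_k$.

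\smallskip
\emph{Step 2: w.h.p.}
\begin{equation}\label{rigid}
Z_{\hat\Pi_k}(\eta_k;E^c)\le C'j^{-1/2}Z_{\hat\Pi_k}(\eta_k).
\end{equation}
Drop the index $k$. For a region $\Lambda$, let $F(\Lambda)=\mu(E^c\mid\sigma_{\Lambda^c})$. Since $\E[F(\Pi^*)\one_{O_j}]\le1/j$, the event $O=\{F(\Pi^*)\le j^{-1/2}\}$ holds w.h.p. For fixed $c$, the variables $F(\Pi(c,s))$ form a bounded backward martingale in $s$. By orthogonality of its increments, the average over $r$ of $\E(F(\hat\Pi)-F(\Pi^*))^2$ is $O((\log R)^3/R)$. Hence, for all hexagons but a fraction $o(1)$,
\begin{equation}\label{rare}
\mu\big(O\cap\{F(\hat\Pi)\ge2j^{-1/2}\}\big)\le R^{-1/2}.
\end{equation}
Let $B$ be the set of $\eta$ with $G(\eta)\ge j^{-1/10}$ for which \eqref{rigid} fails. If $C'$ is large, $\hat\eta\in B$ implies $F(\hat\Pi)\ge2j^{-1/2}$. By \eqref{rare}, the left side of \eqref{dil} is then at most $j^{1/10}R^{-1/2}$. So Proposition \ref{dilation}, applied with arbitrarily small $\delta$, shows that $\eta\notin B$ w.h.p. Together with Step 1, this proves \eqref{rigid}.

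\smallskip
\emph{Step 3: w.h.p. $G_k\ge j^{k/4-1}$.} For $k=1$ this follows from Step 1. For $k>1$, insert one layer along each of the six rays between $\Pi_{k-1}$ and $\Pi_k$. Each sector of the annulus moves by the gradient of the function $N$ which defines $\Pi_k$. The outer boundary becomes that of $\hat\Pi_k$. By \eqref{N}, the inner boundary becomes that of $\hat\Pi_{k-1}$ \emph{translated by $\pm z$}.

Restrict the spins inside the latter to the event $E\pm z$. By \eqref{rigid} for $k-1$ and the induction hypothesis, their partition function is w.h.p. at least $c\,j^{(k-1)/4-1}Z_{\Pi_{k-1}}(\eta_{k-1})$. By Lemma \ref{short} i), the rays cost at most $j^{-6/100}$ w.h.p. Integrate over the annulus, given $\eta_k$. Since $E\pm z\subset E^c$ by \eqref{E}, we find that w.h.p.
$$
Z_{\hat\Pi_k}(\eta_k;E^c)\ge c\,j^{-6/100}\,j^{(k-1)/4-1}Z_{\Pi_k}(\eta_k).
$$
By \eqref{rigid}, $G_k\ge c'j^{44/100}j^{(k-1)/4-1}\ge j^{k/4-1}$.

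\smallskip
In particular, $G_{k_0}\ge j^{C+2}$ w.h.p. Apply \eqref{dil} with $\delta=1/4$, with $O$ the whole space and $B=\{G\ge j^{C+2}\}$. It gives $j^{-C-2}\ge(\log R_{k_0})^{-C}$, which is false for large $j$. So every extremal DLR measure is $\LL$-invariant, and hence so is every DLR measure.
\end{proof}

\begin{coro}
The extremal DLR measures are exactly the $\LL$-ergodic ones. If there is only one $\LL$-invariant DLR measure, then there is only one DLR measure.
\end{coro}

\begin{proof}
The $\LL$-ergodic DLR measures are the extreme points of the set of $\LL$-invariant DLR measures \cite[Chapter 14]{Geo}. By Theorem \ref{main}, this is the set of all DLR measures.
\end{proof}

For example, the planar $XY$ model has a unique translation-invariant DLR measure at every temperature \cite{BFL}. The uniqueness problem recalled in \cite{BBE} is therefore a special case.

\section{Concluding remarks}

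The lattice $\LL$ cannot be enlarged in general, as the Ising antiferromagnet shows. The theorem is false in dimension three \cite{Do2}. It is also false if $w$ may vanish: the point mass at the configuration $x_1+x_2\bmod3$ is a DLR measure for proper $3$-colorings.

Theorem \ref{main} reduces the classification of DLR measures to that of the periodic ones, but it does not count the latter. The proof gives no rate, because the optimal scheme in Section 3 is obtained by compactness. It would be interesting to have a quantitative version.

Finally, we used all four mirror directions. The argument does not cover different horizontal and vertical weights, interactions of longer range, or unbounded interactions on a countable alphabet. For the last of these, it would be natural to ask for a version which includes the infinite DLR measures of \cite{BBE}.

\end{document}
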